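# Private principal component analysis without incoherence

Claude

*Autonomous unpublished manuscript*

**Abstract.** When single entries of an $n\times n$ matrix are protected, any differentially private algorithm for the top singular vector has worst-case error of order $\sqrt n$. Since the work of Hardt and Roth, the standard remedy has been to assume that the singular vectors are incoherent. We show that principal component analysis needs no such assumption. For every symmetric matrix and every $k$, we privately find, in polynomial time, $k$ directions whose removal leaves top eigenvalue at most $\lambda_{k+1}+\tilde O(\sqrt k/\varepsilon)$. The error is polylogarithmic in the dimension and does not involve coherence, rank, norm or a spectral gap. It is optimal up to logarithmic factors for every $k$. As a consequence we determine, up to the same factors, the minimax error for the top eigenvector of a positive semidefinite matrix under any given decay of its spectrum. The algorithm also protects whole rows of a sparse data matrix.

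## 1 Introduction

Principal component analysis is used to replace a large dimension $n$ by a small dimension $k$. Differential privacy threatens to undo this. Adding noise to every entry of a sensitive matrix perturbs its spectrum by about $\sqrt n/\varepsilon$, which can exceed the whole signal.

Hardt and Roth [HR13] asked whether a nearly dimension-free error is possible. They showed that the answer depends on the *coherence* $\mu\in[1,n]$ of the matrix, which measures how large a coordinate of a singular vector can be. Under a decay condition on the spectrum they computed a top singular vector with error about $\sqrt\mu/\varepsilon$, and they proved a matching lower bound for every $\mu$. Later work weakened the notion of coherence and improved the dependence on $k$, but kept the assumption. Yet one heavily connected vertex, or one variable of unusually large variance, can make the coherence as large as $n$.

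We ask whether the assumption is needed at all. There are two ways to say what principal components do. They capture the large values of the quadratic form, and they leave no large value behind:
$$\lambda_k(A)=\max_{\dim V=k}\ \min_{x\in V,\ \|x\|=1}x^TAx,\qquad \lambda_{k+1}(A)=\min_{\dim V=k}\ \max_{x\perp V,\ \|x\|=1}x^TAx .$$
The top eigenspace solves both problems. The second is the usual spectral-norm guarantee for PCA: if $A=Y^TY$ and $\Pi$ projects onto $V$, its objective is $\|Y-Y\Pi\|^2$.

Privacy separates the two. Take a star whose edges carry random private signs. Its top eigenvector reveals the signs, so the first problem is hard. The second is solved by removing the center. We prove that the second problem has a nearly dimension-free private solution for *every* matrix. For positive semidefinite matrices with a decaying spectrum, this solves the first problem as well.

### 1.1 Our Results

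Here two symmetric matrices are neighbors if they differ by at most 1 in one entry and its mirror image. The notation $\tilde O$ hides powers of $\log(n/\delta)$. All algorithms are $(\varepsilon,\delta)$-differentially private, run in polynomial time, and succeed with probability $1-\delta$.

**Theorem 1.1 (Informal).** *Given any symmetric matrix $A$ and any $k<n$, one can privately compute a positive semidefinite matrix $P$ of rank at most $k$ such that*
$$A\preceq P+\Big(\lambda_{k+1}(A)+\tilde O(\sqrt k/\varepsilon)\Big)I .$$
*In particular, $x^TAx\le\lambda_{k+1}(A)+\tilde O(\sqrt k/\varepsilon)$ for every unit vector $x$ orthogonal to the range of $P$.*

We know of no earlier bound below $\sqrt n/\varepsilon$ that holds for all inputs, even for $k=1$. The best coherence-based bounds scale with $\sqrt{k\mu_k}/\varepsilon$, where $\mu_k\in[1,n/k]$ is the coherence of the top $k$ singular vectors [dN25]. Theorem 1.1 attains, for every matrix, the scale that corresponds to perfect incoherence. This cannot be improved.

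**Theorem 1.2 (Informal).** *For all $k<n$, error $\Omega(\sqrt k/\varepsilon)$ is necessary, even for positive semidefinite matrices of rank $k$.*

Next we return to the objective of Hardt and Roth. For positive semidefinite inputs, such as covariance and kernel matrices, the spectrum takes the place of coherence.

**Theorem 1.3 (Informal).** *Given any $A\succeq0$, one can privately compute a unit vector $x$ with*
$$\|Ax\|\ \ge\ x^TAx\ \ge\ \lambda_1(A)-\min_{k\ge1}\Big(\lambda_{k+1}(A)+\tilde O(\sqrt k/\varepsilon)\Big).$$
*For every prescribed decay of the eigenvalues, this is the minimax error up to logarithmic factors and an additive $\tilde O(1/\varepsilon)$.*

For example, the error is $\tilde O(\sqrt r/\varepsilon)$ for matrices of rank $r$, and $\tilde O(\varepsilon^{-2/3}(\operatorname{tr}A)^{1/3}+1/\varepsilon)$ for all $A\succeq 0$. The top $k$-dimensional eigenspace is recovered to small angle once $\lambda_k\gg\lambda_{k+1}+\tilde O(\sqrt k/\varepsilon)$, however localized it is.

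The term $\lambda_{k+1}$ is unavoidable without further assumptions. For an incoherent matrix with many large eigenvalues, the earlier algorithms can therefore give a better top eigenvector.

There are also consequences without positivity.

**Theorem 1.4 (Informal).** *For every symmetric $A$, one can privately compute a unit vector $x$ with*
$$\|Ax\|\ge\tfrac{\sqrt3}{2}\big(\sigma_1(A)-\sigma_{k+1}(A)\big)-\tilde O(\sqrt k/\varepsilon).$$
*For every rectangular $A$, one can privately compute projections $\Pi_1,\Pi_2$ of rank at most $k$ with*
$$\|(I-\Pi_1)A(I-\Pi_2)\|\le\sigma_{k+1}(A)+\tilde O(\sqrt k/\varepsilon).$$

### 1.2 Protecting whole rows

The proof works for a broader notion of neighbors, which includes the following cases.

**Corollary 1.5.** *Let $Y$ have $n$ columns and rows of norm at most 1. Suppose every row has at most $q$ nonzero entries, and neighbors differ by adding or removing a row. One can privately compute a rank-$k$ projection $\Pi$ with*
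$$\|Y-Y\Pi\|^2\le\sigma_{k+1}(Y)^2+\tilde O(\sqrt{kq}/\varepsilon).$$
*If instead the rows come from a public set of $N$ vectors, the additive error is $\varepsilon^{-1}\sqrt k\,\mathrm{polylog}(nN/\delta)$ and the running time is polynomial in the input size and $N$.*

In a ratings matrix, $q$ is the number of items that one user rates. The standard bound for this task is $\tilde O(\sqrt n/\varepsilon)$ [DTTZ14].

### 1.3 Our Techniques

A heuristic for $k=1$ explains why coherence disappears. Choose $\theta$ so that $M=A-\theta I$ has exactly one positive eigenvalue. For *any* $x$ with $x^TMx>0$, the reverse Cauchy–Schwarz inequality gives $M\preceq vv^T/x^TMx$, where $v=Mx$. So we are free to use a well-spread $x$ instead of the eigenvector.

Let $x$ maximize $x^TMx$ over the cube $[-1,1]^n$. Then $x^TMx=\|v\|_1$. Since $\|x\|_\infty\le1$, computing $Mx$ calls for noise $\tilde O(1/\varepsilon)$ per coordinate. Thresholding then gives $\hat v$ with $\|v-\hat v\|^2\le\tilde O(\|v\|_1/\varepsilon)$. Every unit $z\perp\hat v$ satisfies
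$$z^TMz\le\|v-\hat v\|^2/\|v\|_1=\tilde O(1/\varepsilon).$$
This is not a private algorithm, because $x$ depends on the data. It also does not handle $k>1$.

Our algorithm maintains a public upper bound
$$A\preceq\theta I+(\text{low rank})+D$$
and repeatedly halves the trace of $D$. In each round, a concave program splits what remains of $A$ into an incoherent part and a part of small trace that absorbs the coherent directions. Because $A-\theta I$ has at most $k$ positive eigenvalues, the first part has Frobenius norm $O(\sqrt k)$ when measured relative to $D$. Both parts are explicit functions of the optimizer, and the optimizer is stable on every input.

The key point is a cancellation. If $D$ has trace $s$, the noise lives in a dimension proportional to $s$, while the squared sensitivity is proportional to $k/s$. Their product depends on neither $s$ nor $n$.

After logarithmically many rounds, the low-rank part has rank $\tilde O(k)$. A second procedure reduces the rank to $k$ by estimating Schur complements from Gaussian samples.

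### 1.4 Related Work

Worst-case algorithms for private PCA appear in [BDMN05, CSS12, KT13, DTTZ14]. Their errors grow polynomially with the dimension.

Coherence entered the subject in [HR12, HR13], and the private power method was sharpened in [HP14, BDWY16]. The closest result to ours is by d'Orsi and Novikov [dN25]. They recover the top $k$ singular space to angle $\tilde O\big(\sqrt{k\mu_k}/(\varepsilon(\sigma_k-\sigma_{k+1}))\big)$. Coherence-adaptive algorithms for row-level privacy are given in [NEN26, LNEN26]. Dimension-free subspace recovery for arbitrary rows is possible when the ratio $\sigma_k/\sigma_{k+1}$ grows polynomially with the dimension [SS21, Tsf24]. Outside privacy, Musco and Woodruff [MW17] showed that positive semidefiniteness can replace incoherence in sublinear-time low-rank approximation.

We borrow several ideas.

- Releasing Gaussian samples whose covariance solves a regularized semidefinite program is due to Eliáš, Kapralov, Kulkarni and Lee [EKKL20].
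- That idea underlies recent algorithms for private cuts [E+26, LM26]. The first of these also shrinks a residual weight geometrically.
- The privacy of Gaussian samples is used in [BBDS12, AKTVZ23].
- Our rank reduction resembles private recursive preconditioning [KLSU19].
- The thresholding step in the heuristic is akin to the projection mechanism [NTZ13].
- The lower bound is a reconstruction argument in the manner of [DN03, HR13].

## 2 Preliminaries

We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\langle A,B\rangle=\operatorname{tr}(A^TB)$. Eigenvalues are in decreasing order, and $M_+$ is the positive part of a symmetric matrix $M$. The symbol $G$ denotes a fresh standard Gaussian vector in the Euclidean space of symmetric matrices of the appropriate size.

Fix a public set $\mathcal U\subset\mathbb R^n$ of $N$ vectors of norm at most 1 that contains the standard basis.

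**Definition 2.1.** Symmetric matrices $A,A'$ are *neighbors* if $E=A-A'$ satisfies
$$E^2\preceq\sum_{u\in\mathcal U}w_uuu^T$$
for some $w\ge0$ with $\sum_uw_u\le1$. An algorithm $\mathcal M$ is *$(\varepsilon,\delta)$-differentially private* if $\Pr\{\mathcal M(A)\in S\}\le e^\varepsilon\Pr\{\mathcal M(A')\in S\}+\delta$ for all neighbors and all events $S$.

Taking inner products with $I$ and with any $X\succeq0$ gives
$$\|E\|_F\le1,\qquad \|EX^{1/2}\|_F^2\le\max_{u\in\mathcal U}u^TXu. \tag{1}$$

The models of the introduction are special cases after rescaling the input.

- If $E$ changes one entry and its mirror image by at most 1, then $E/\sqrt2$ qualifies with $\mathcal U$ the standard basis.
- If $E=\pm yy^T$ with $\|y\|\le1$ and $\|y\|_1^2\le q$, then $E/\sqrt q$ qualifies with the same $\mathcal U$. Indeed $yy^T\preceq\|y\|_1\operatorname{diag}(|y_i|)$.
- If $E=\pm uu^T$ with $u\in\mathcal U$, then $E$ qualifies.

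Throughout, $1\le k<n$, $0<\varepsilon\le1$ and $0<\delta\le1/2$. We put
$$L=\lceil\log_2(N/\delta)\rceil+7,\qquad \nu=7L/\varepsilon,\qquad \tau=500\,\nu\sqrt{k+L^3},\qquad \eta=L\tau .$$

### 2.1 Measurements

Let $\alpha=1+2L/\varepsilon$. A randomized step is a *measurement* if, for any fixed earlier outputs, its output distributions on neighbors have Rényi divergence of order $\alpha$ at most $\alpha/\nu^2$. A quantity is *public* if it is determined by earlier outputs.

**Lemma 2.2.**

1. *Any adaptive sequence of at most $7L$ measurements is $(\varepsilon,\delta)$-differentially private.*
2. *Suppose a function with values in a Euclidean space changes by at most $\Delta$ between neighbors. Adding a standard Gaussian vector scaled by $\nu\Delta$ is a measurement.*
3. *Suppose $\Sigma(A)\succ0$ satisfies $\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I\|_F\le1/(\nu\sqrt T)$ for all neighbors. Drawing $T$ independent samples from $N(0,\Sigma)$ is a measurement.*

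*Proof.* We use three facts from [Mir17]. Rényi bounds add under adaptive composition. A total bound $\rho$ implies $(\rho+\log(1/\delta)/(\alpha-1),\delta)$-privacy. The step in item 2 has divergence at most $\alpha/(2\nu^2)$.

Item 2 follows at once. For item 1, $\alpha\le3L/\varepsilon$ gives $7L\alpha/\nu^2\le\varepsilon/2$, and also $\log(1/\delta)/(\alpha-1)\le\varepsilon/2$.

For item 3, let $1+d_i$ be the eigenvalues of $\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}$. Then $|\alpha d_i|\le\alpha/\nu\le1/2$. Direct integration shows that one sample has divergence
$$\frac1{2(\alpha-1)}\sum_i\big(\alpha\log(1+d_i)-\log(1+\alpha d_i)\big)\le\frac{\alpha^2}{2(\alpha-1)}\sum_id_i^2\le\frac{\alpha}{\nu^2T}.$$
We used $\alpha\ge2$ and $x-x^2\le\log(1+x)\le x$ for $|x|\le1/2$. Summing over the $T$ samples finishes the proof. ∎

### 2.2 Two matrix facts

**Lemma 2.3.** *For symmetric $X,X'$ and 1-Lipschitz $f$, we have $\|f(X)-f(X')\|_F\le\|X-X'\|_F$. For $X,X'\succ0$,*
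$$\langle\log X-\log X',X-X'\rangle\ge4\|X^{1/2}-X'^{1/2}\|_F^2 .$$

*Proof.* Let $(a_i,x_i)$ and $(b_j,x'_j)$ be the eigenpairs of $X$ and $X'$. For any functions $f,g$,
$$\langle f(X)-f(X'),g(X)-g(X')\rangle=\sum_{i,j}\langle x_i,x'_j\rangle^2\,(f(a_i)-f(b_j))(g(a_i)-g(b_j)).$$
So both claims reduce to scalars. The second scalar inequality is Cauchy–Schwarz applied to $2(\sqrt a-\sqrt b)=\int_b^a t^{-1/2}dt$. ∎

**Lemma 2.4 (Inertia).** *Suppose $M$ has at most $k$ positive eigenvalues, $D\succeq0$ and $M\preceq D$. Then $M\preceq D^{1/2}QD^{1/2}$ for an orthogonal projection $Q$ of rank at most $k$.*

*Proof.* For $t>0$ let $D_t=D+tI$. The matrix $D_t^{-1/2}MD_t^{-1/2}$ is at most $I$. By Sylvester's law of inertia, it has at most $k$ positive eigenvalues. Hence it is at most the projection $Q_t$ onto its positive eigenspace, so $M\preceq D_t^{1/2}Q_tD_t^{1/2}$. Let $t\to0$ along a sequence on which $Q_t$ converges. ∎

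## 3 Halving the trace of an upper bound

In this section $M$ is the private matrix $A$ minus a public matrix. We are also given a public $D\succeq0$ and a public number $s\ge L\eta$ with $\operatorname{tr}D\le s$. Put
$$\bar D=(D-\eta I)_+,\qquad \bar M=M-2\eta I,\qquad \gamma=\frac{48k}s,\qquad \omega=\frac s{48N}.$$
The rank of $\bar D$ is at most $s/\eta$.

Let $\mathcal K=\{X\succeq0: u^TXu\le L\text{ for all }u\in\mathcal U\}$. Every $X\in\mathcal K$ has trace at most $nL$, so $\mathcal K$ is compact. Let $X$ maximize, over $\mathcal K$, the strictly concave function
$$F(X)=\langle\bar M,X\rangle-\frac\gamma2\|\bar D^{1/2}X\bar D^{1/2}\|_F^2-\tau\operatorname{tr}(X\log X-X)-\omega\sum_{u\in\mathcal U}e^{u^TXu}. \tag{2}$$

The maximizer is positive definite. If it were singular, replacing it by $(1-t)X+tI\in\mathcal K$ would gain at least $\tau t\log(1/t)-O(t)$, which is positive for small $t$. Define
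$$Z=\gamma\bar D^{1/2}X\bar D^{1/2},\qquad y_u=\omega e^{u^TXu}.$$

The first lemma holds for every input and is the source of privacy.

**Lemma 3.1 (Stability).** *For neighboring inputs,*
$$\|X^{1/2}-X'^{1/2}\|_F\le\frac{\sqrt L}{2\tau},\qquad \|Z-Z'\|_F\le\frac12\sqrt{\frac{\gamma L}\tau}.$$

*Proof.* Write $F(X)=\langle\bar M,X\rangle-\Psi(X)$. Put $E=\bar M-\bar M'$, $H=X^{1/2}-X'^{1/2}$ and $h=\|H\|_F$. Adding the first-order optimality conditions of the two programs gives
$$\langle\nabla\Psi(X)-\nabla\Psi(X'),X-X'\rangle\le\langle E,X-X'\rangle .$$

On the left, the quadratic term of $\Psi$ contributes $\|Z-Z'\|_F^2/\gamma$. The entropy contributes at least $4\tau h^2$ by Lemma 2.3. The exponential terms are convex, so their contribution is nonnegative.

On the right, $X-X'=HX^{1/2}+X'^{1/2}H$. By (1) and the definition of $\mathcal K$,
$$\langle E,X-X'\rangle\le h\big(\|EX^{1/2}\|_F+\|EX'^{1/2}\|_F\big)\le2h\sqrt L .$$
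Therefore
$$\|Z-Z'\|_F^2/\gamma\le2h\sqrt L-4\tau h^2 .$$
The right side must be nonnegative, which bounds $h$. It is also at most $L/(4\tau)$, which bounds $\|Z-Z'\|_F$. ∎

The second lemma uses the spectrum of $M$ and is the source of accuracy.

**Lemma 3.2 (Decomposition).** *Suppose $M\preceq D$ and $M$ has at most $k$ positive eigenvalues. Then $\|Z\|_F^2\le12k$, $\sum_uy_u\le s/16$, and*
$$M\preceq\bar D^{1/2}Z\bar D^{1/2}+\sum_uy_uuu^T+4\eta I .$$

*Proof.* The matrix $M-\eta I$ is at most $\bar D$ and has at most $k$ positive eigenvalues. By Lemma 2.4, $\bar M\preceq\bar D^{1/2}Q\bar D^{1/2}-\eta I$ for a projection $Q$ with $\|Q\|_F\le\sqrt k$. Since $\eta=L\tau$,
$$F(X)\le\frac1\gamma\Big(\sqrt k\|Z\|_F-\frac12\|Z\|_F^2\Big)-\tau\operatorname{tr}(X\log X-X+LX)-\sum_uy_u .$$
We have $\sqrt k\,z-z^2/2\le k-z^2/4$ for all $z$, and $x\log x-x+Lx\ge-e^{-L}$ for $x\ge0$. Also $F(X)\ge F(0)=-\omega N$. Together these give
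$$\frac{\|Z\|_F^2}{4\gamma}+\sum_uy_u\le\frac k\gamma+\omega N+\tau ne^{-L}\le\frac s{16},$$
because each of the three terms is at most $s/48$. This proves the first two claims.

It follows that $e^{u^TXu}\le3N$, so $u^TXu<L$ for every $u$. Thus $X$ lies in the interior of $\mathcal K$, and $\nabla F(X)=0$. That is,
$$\bar M=\bar D^{1/2}Z\bar D^{1/2}+\tau\log X+\sum_uy_uuu^T .$$
Finally, $\tau\log X\preceq\tau\log(nL)\,I\preceq2\eta I$. ∎

### 3.1 Releasing the decomposition

We release $Z$ with Gaussian noise. We do not need to perturb the weights $y_u$ directly. An additive estimate of $u^TXu$ already determines $y_u$ up to a constant factor.

> **Figure 1: Halve$(M,D,s)$**
>
> 1. Compute $X$ and $Z$ from (2). Let $\Pi$ project onto the range of $\bar D$.
> 2. Release $\hat Z=Z+\nu\sqrt{\gamma L/\tau}\;\Pi G\Pi$.
> 3. Release $T=400L^3$ samples $g_1,\dots,g_T\sim N(0,X+LI)$.
> 4. For $u\in\mathcal U$, let $\hat p_u=\frac1T\sum_t\langle u,g_t\rangle^2-L\|u\|^2$ and $\hat y_u=\omega e^{\hat p_u+1/2}$.
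>
> **Output:** $P=\bar D^{1/2}(\hat Z-\frac18I)_+\bar D^{1/2}$ and $D_{\rm new}=\frac14\bar D+\sum_u\hat y_uuu^T$.

**Lemma 3.3.** *On every input, Halve makes two measurements and outputs positive semidefinite matrices.*

*Proof.* Both $Z$ and $Z'$ are supported on the range of $\bar D$. So step 2 is a measurement by Lemmas 3.1 and 2.2.

For step 3, let $\Sigma=X+LI$ and $H=X'^{1/2}-X^{1/2}$. Then $\Sigma'-\Sigma=HX^{1/2}+X^{1/2}H+H^2$. Also $\|\Sigma^{-1/2}X^{1/2}\|\le1$ and $\|\Sigma^{-1/2}\|\le L^{-1/2}$. Using only $\|H\|_F\le\sqrt L/\tau$, we get
$$\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I\|_F\le\frac{2\|H\|_F}{\sqrt L}+\frac{\|H\|_F^2}L\le\frac3\tau\le\frac1{\nu\sqrt T}.$$
Lemma 2.2 applies. Both outputs are positive semidefinite by construction. ∎

**Lemma 3.4.** *Suppose $M\preceq D$ and $M$ has at most $k$ positive eigenvalues. Except with probability $2e^{-L}$,*
$$M\preceq P+D_{\rm new}+4\eta I,\qquad \operatorname{tr}D_{\rm new}\le s/2,\qquad \operatorname{rank}P\le3072k,\qquad \|P\|\le\sqrt{12k}\,s .$$

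*Proof.* Both $L$ and the rank of $\Pi$ are at most $s/\eta$. By Fact A.1(1), except with probability $e^{-L}$,
$$\|\hat Z-Z\|\le\nu\sqrt{\frac{48kL}{s\tau}}\cdot(2+\sqrt2)\sqrt{\frac s{L\tau}}\le\frac{24\nu\sqrt k}\tau<\frac1{20}.$$
This is the step in which $s$ cancels. From here on we use only $\|\hat Z-Z\|\le1/16$.

Let $\tilde Z=(\hat Z-\frac18I)_+$. Then $Z\preceq\tilde Z+\frac3{16}I$ and $\|\tilde Z\|\le\|Z\|\le\sqrt{12k}$. The rank of $\tilde Z$ is at most the number of eigenvalues of $Z$ above $1/16$. That number is at most $256\|Z\|_F^2\le3072k$. This proves the claims about the rank and norm of $P$.

Each $\langle u,g_t\rangle$ has variance at most $2L$. By Fact A.1(2) and a union bound, except with probability $2Ne^{-2L}\le e^{-L}$, we have $|\hat p_u-u^TXu|\le2/5$ for all $u$. Hence $y_u\le\hat y_u\le ey_u$, and
$$\operatorname{tr}D_{\rm new}\le s/4+es/16\le s/2 .$$
Substituting $Z\preceq\tilde Z+\frac3{16}I$ and $y_u\le\hat y_u$ into Lemma 3.2 gives the upper bound on $M$. ∎

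## 4 Reducing the rank to $k$

Repeated halving will produce a public $B\succeq0$ of rank $m\le6400kL$ with $M\preceq B$. Here $M$ is $A$ minus a public multiple of the identity. We now lower this bound inside its own range until at most $k$ positive eigenvalues remain. The intermediate bounds may be indefinite.

> **Figure 2: Reduce$(M,B)$**
>
> 1. If $B=0$, output $0$. Otherwise let $V\in\mathbb R^{n\times m}$ be an orthonormal basis of the range of $B$, and put $S_0=V^TBV$.
> 2. For $j=0,\dots,2L-1$:
>    - Let $K_j=\big(\eta I+(j\eta I+VS_jV^T-M)_+\big)^{-1}$.
>    - Release $T'=600^2kL$ samples $g_t\sim N(0,K_j)$.
>    - Let $\hat\Gamma_j=\frac3{2T'}\sum_tV^Tg_tg_t^TV$ and $S_{j+1}=S_j-\hat\Gamma_j^{-1}$.
>
> **Output:** $P=V(S_{2L})_+V^T$, truncated to its $k$ largest eigenvalues.

**Lemma 4.1.** *On every input, Reduce makes at most $2L$ measurements. Let $\zeta=1/(4^L-1)$. Suppose $M\preceq B$ and $M+\zeta B$ has at most $k$ positive eigenvalues. Then $M\preceq P+2L\eta I$, except with probability $2Le^{-L}$.*

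*Proof.* We begin with privacy. Drop the index $j$. By Lemma 2.3 and (1), neighbors satisfy $\|K^{-1}-K'^{-1}\|_F\le1$. The matrices $K^{-1/2}K'K^{-1/2}$ and $K'^{1/2}K^{-1}K'^{1/2}$ have the same eigenvalues, and $K'\preceq I/\eta$. Hence
$$\|K^{-1/2}K'K^{-1/2}-I\|_F=\|K'^{1/2}(K^{-1}-K'^{-1})K'^{1/2}\|_F\le\frac1\eta\le\frac1{\nu\sqrt{T'}} .$$
So each round is a measurement.

For accuracy, let $\Gamma_j=V^TK_jV$. By Fact A.1(3), we may assume that $\Gamma_j\preceq\hat\Gamma_j\preceq2\Gamma_j$ in every round. We use the Schur complement identity
$$v^T\Gamma_j^{-1}v=\min\{x^TK_j^{-1}x:\ V^Tx=v\}. \tag{3}$$

*The bound stays valid.* We claim that $M\preceq j\eta I+VS_jV^T$ for all $j$. This holds for $j=0$. If it holds for $j$, then
$$K_j^{-1}=(j+1)\eta I+VS_jV^T-M. \tag{4}$$
By (3), $K_j^{-1}\succeq V\Gamma_j^{-1}V^T\succeq V\hat\Gamma_j^{-1}V^T$. This is the claim for $j+1$.

*The bound approaches any competitor.* Let $S$ be any symmetric matrix with $M\preceq VSV^T$. By (4), $K_j^{-1}\succeq V(S_j-S)V^T$. By (3), $\Gamma_j^{-1}\succeq S_j-S$. Therefore
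$$S_{j+1}-S\preceq S_j-S-\tfrac12\Gamma_j^{-1}\preceq\tfrac12(S_j-S).$$
With $\xi=4^{-L}$, iterating gives $S_{2L}\preceq(1-\xi)S+\xi S_0$.

*A good competitor exists.* Apply Lemma 2.4 to $M+\zeta B\preceq(1+\zeta)B$. It gives $R\succeq0$ of rank at most $k$ with $M+\zeta B\preceq VRV^T$. Take $S=R-\zeta S_0$. Since $(1-\xi)\zeta=\xi$, we obtain $S_{2L}\preceq(1-\xi)R$.

Thus $S_{2L}$ has at most $k$ positive eigenvalues, and the truncation does nothing. Hence $M\preceq2L\eta I+VS_{2L}V^T\preceq2L\eta I+P$. ∎

## 5 Private PCA for arbitrary matrices

We start from the bound given by entrywise noise, halve its trace until it is negligible, and then reduce the rank.

> **Figure 3: Private PCA$(A,k)$**
>
> 1. Release $\hat A=A+\nu G$ and $\theta_0=\lambda_{k+1}(A)+\eta+\nu g$, where $g\sim N(0,1)$.
> 2. Put $b=\nu(2\sqrt n+\sqrt{2L})$, $P_0=(\hat A-(\theta_0+b)I)_+$ and $D_0=2bI$.
> 3. Put $s_j=2bn/2^j$. Let $J\ge0$ be least with $s_J\le L\eta$. For $j=0,\dots,J-1$, let
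> $$M_j=A-(\theta_0+4j\eta)I-\sum_{i\le j}P_i,\qquad (P_{j+1},D_{j+1})=\text{Halve}(M_j,D_j,s_j).$$
> 4. Put $B=\sum_{j=0}^JP_j$ and $\theta_1=\theta_0+9L\eta$.
>
> **Output:** $P=\text{Reduce}(A-\theta_1I,B)$ and $\theta=\theta_1+2L\eta$.
>
> If the public trace or rank precondition of a subroutine fails, stop and output zeros.

**Theorem 5.1.** *Private PCA is $(\varepsilon,\delta)$-differentially private. For every symmetric $A$, it outputs a number $\theta$ and a matrix $P\succeq0$ of rank at most $k$ such that, with probability at least $1-\delta$,*
$$A\preceq P+\theta I,\qquad \theta\le\lambda_{k+1}(A)+O(\Delta_k),\qquad\text{where }\ \Delta_k=\frac{L^3\sqrt{k+L^3}}\varepsilon .$$

*Proof.* We have $s_0\le n^{3/2}L\eta$, so $J\le2L$. By (1), step 1 makes two measurements. The total is at most $2+2J+2L\le6L+2$, and privacy follows from Lemma 2.2.

Each measurement has an accuracy event that fails with conditional probability at most $e^{-L}$. Since $7Le^{-L}\le\delta$, we may assume that all these events hold. For step 1 they are
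$$\|\hat A-A\|\le b,\qquad \lambda_{k+1}(A)\le\theta_0\le\lambda_{k+1}(A)+2\eta .$$
They imply that $P_0$ has rank at most $k$, and that $M_0=A-\theta_0I-P_0\preceq D_0$.

Define $M_J$ by the same formula as the other $M_j$. Every $M_j$ is at most $A-\theta_0I$, so it has at most $k$ positive eigenvalues. By Lemma 3.4 and induction, $M_j\preceq D_j$ and $\operatorname{tr}D_j\le s_j$ for all $j\le J$. Since $D_J\preceq L\eta I$ and $4J\le8L$,
$$A-\theta_1I\preceq B,\qquad \operatorname{rank}B\le k+3072kJ\le6400kL .$$

It remains to check the last hypothesis of Lemma 4.1. Let $W$ be the span of the bottom $n-k$ eigenvectors of $A$, and let $x\in W$ be a unit vector. The matrix $(A-(\theta_0+b)I)_+$ vanishes on $W$. By Lemma 2.3, it differs from $P_0$ by at most $\|\hat A-A\|_F\le b\sqrt n\le s_0$ in norm. Adding the bounds on $\|P_j\|$ from Lemma 3.4 gives
$$x^TBx\le s_0+2\sqrt{12k}\,s_0\le8\sqrt k\,s_0\le8n^2L\eta .$$
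As $\zeta\le n^{-2}$,
$$x^T(A-\theta_1I+\zeta B)x\le-9L\eta+8L\eta<0 .$$
So $A-\theta_1I+\zeta B$ has at most $k$ positive eigenvalues. Lemma 4.1 now gives $A\preceq P+\theta I$. Finally, $\theta\le\lambda_{k+1}(A)+12L\eta$ and $L\eta=O(\Delta_k)$. ∎

**Remark (Running time).** We work with real arithmetic, eigendecompositions and exact Gaussian samples. The only other operation is maximizing (2).

The identity in the proof of Lemma 2.3 shows that $F$ is $\tau/(nL)$-strongly concave on $\mathcal K$ in the Frobenius norm. The set $\mathcal K$ is bounded, contains the unit Frobenius ball around $I$, and has a separation oracle. So the ellipsoid method finds a feasible point within distance $\rho$ of $X$ in time polynomial in $N$, the size of the input and parameters, and $\log(1/\rho)$.

Such an error moves $X^{1/2}$ by at most $\sqrt{n\rho}$ and $Z$ by at most $48k\rho$ in Frobenius norm, and moves each $u^TXu$ by at most $\rho$. Lemma 3.3 tolerates twice the sensitivities of Lemma 3.1. Lemma 3.4 proves accuracies $1/20$ and $2/5$ where $1/16$ and $1/2$ suffice. Hence an inverse polynomial $\rho$ preserves both privacy and accuracy.

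The algorithm uses at most $6L+2$ of the $7L$ available measurements. We spend a few of the rest below.

### 5.1 Positive semidefinite matrices

**Theorem 5.2.** *There is an $(\varepsilon,\delta)$-differentially private algorithm that outputs orthonormal vectors $v_1,\dots,v_k$ with the following guarantee. Let $\Pi$ project onto their span. If $A\succeq0$, then with probability at least $1-\delta$, for some $\kappa\le\lambda_{k+1}(A)+O(\Delta_k)$:*

1. *$\|A^{1/2}(I-\Pi)\|^2\le\kappa$.*
2. *$v_i^TAv_i\ge\lambda_i(A)-\kappa$ for every $i\le k$.*
3. *If $\lambda_j(A)>0$, every unit $x$ in the span of the top $j$ eigenvectors has $\|(I-\Pi)x\|^2\le\kappa/\lambda_j(A)$.*

*Alternatively, the algorithm can choose $k$ itself. Then, with $\lambda_{n+1}=0$,*
$$v_1^TAv_1\ge\lambda_1(A)-\min_{1\le k\le n}\big(\lambda_{k+1}(A)+O(\Delta_k)\big).$$

*Proof.* Run Private PCA. Let the columns of $V$ be an orthonormal basis of a $k$-dimensional space containing the range of $P$, and put $\Pi=VV^T$. Then $(I-\Pi)A(I-\Pi)\preceq\theta I$, which is item 1 with $\theta$ in place of $\kappa$.

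For item 3, write $x=A^{1/2}z$ with $\|z\|^2\le1/\lambda_j(A)$ and apply item 1.

For item 2, note that
$$A=A^{1/2}\Pi A^{1/2}+A^{1/2}(I-\Pi)A^{1/2}.$$
The first term has the same nonzero eigenvalues as $V^TAV$. The second has norm at most $\theta$. By Weyl's inequality, $\lambda_i(V^TAV)\ge\lambda_i(A)-\theta$.

Release $V^TAV+\nu G$. This is one measurement, and its spectral error is at most $\eta$ by Fact A.1(1). Let $v_1,\dots,v_k$ be its eigenvectors in decreasing order of eigenvalue, mapped to $\mathbb R^n$ by $V$. Then $v_i^TAv_i\ge\lambda_i(A)-\theta-2\eta$. Take $\kappa=\theta+2\eta$.

To choose $k$, first add $N(0,\nu^2)$ noise to each eigenvalue of $A$. This is one measurement, by (1) and the Hoffman–Wielandt inequality. Except with probability $e^{-L}$, all errors are at most $2\nu\sqrt L=O(\Delta_1)$. Choose $k$ to minimize the noisy value of $\lambda_{k+1}(A)+C\Delta_k$, where $C$ is the constant in the bound on $\kappa$. If $k=n$, use $V=I$ and $\theta=0$. ∎

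Corollary 1.5 is item 1 applied to $A=Y^TY$, rescaled as described after Definition 2.1.

### 5.2 Indefinite and rectangular matrices

*Proof of Theorem 1.4.* Let $A$ be symmetric. Run Private PCA on $A$ and on $-A$, each with parameters $(\varepsilon/2,\delta/2)$. Let $V$ be an orthonormal basis of a space of dimension between 1 and $2k$ that contains both output ranges. Since $\lambda_{k+1}(\pm A)\le\sigma_{k+1}(A)$, there is $\kappa\le\sigma_{k+1}(A)+O(\Delta_k)$ such that $|w^TAw|\le\kappa\|w\|^2$ for all $w$ orthogonal to $V$.

Write a unit vector as $v+w$, with $v$ in the range of $V$ and $w$ orthogonal to it. Put $t=\|v\|^2$. Then
$$|(v+w)^TA(v+w)|\le|(Av)^T(v+2w)|+\kappa\le\|AV\|\sqrt{t(4-3t)}+\kappa\le\tfrac2{\sqrt3}\|AV\|+\kappa .$$
Hence $\|AV\|\ge\frac{\sqrt3}2(\sigma_1(A)-\kappa)$.

The matrix $C=(V^TA^2V)^{1/2}$ has Frobenius sensitivity at most $\sqrt2$. To see this, apply Lemma 2.3 with $f(x)=|x|$ to the symmetric block matrix with off-diagonal blocks $AV$ and $(AV)^T$. Release $C$ with one measurement, and let $z$ be the top eigenvector of the result. Then $x=Vz$ satisfies
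$$\|Ax\|=\|Cz\|\ge z^TCz\ge\|AV\|-O(\Delta_k).$$

Now let $A$ be rectangular, with both dimensions larger than $k$. Apply Theorem 5.1 to $\begin{pmatrix}0&A\\A^T&0\end{pmatrix}$, whose $(k+1)$-st eigenvalue is $\sigma_{k+1}(A)$. Restrict the range of $P$ to each of the two blocks of coordinates, and let $\Pi_1,\Pi_2$ project onto the resulting spaces. If $x,y$ are unit vectors with $\Pi_1x=0$ and $\Pi_2y=0$, then $(x,y)/\sqrt2$ is orthogonal to the range of $P$. Hence $x^TAy\le\theta$. ∎

## 6 Lower Bound

The lower bounds already hold for changes of a single symmetric pair of entries.

**Theorem 6.1.** *Let $\varepsilon\le1$ and $\delta\le\varepsilon/40$.*

1. *Let $1\le k<n$. For every $(\varepsilon,\delta)$-differentially private algorithm that outputs a subspace $V$ of dimension at most $k$, there is $A\succeq0$ of rank $k$ such that, with probability at least $1/32$,*
$$\max_{x\perp V,\ \|x\|=1}x^TAx\ge\lambda_{k+1}(A)+\frac{\sqrt k}{64\varepsilon}.$$
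2. *Let $t_1\ge\dots\ge t_n\ge t_{n+1}=0$, and suppose $\Phi=\min_{1\le k\le n}(t_{k+1}+\sqrt k/\varepsilon)$ exceeds $3/\varepsilon$. For every $(\varepsilon,\delta)$-differentially private algorithm that outputs a unit vector $x$, there is $A\succeq0$ with $\lambda_i(A)\le t_i$ for all $i$ such that, with probability at least $1/32$,*
$$\|Ax\|\le\lambda_1(A)-\Omega(\Phi).$$

*Proof.* Let $\ell=\lfloor1/\varepsilon\rfloor$ and $a=\ell/2$, so that $a\ge1/(4\varepsilon)$. For $z\in\{-1,1\}^d$, define
$$A_z=a\begin{pmatrix}\sqrt d&z^T\\z&\sqrt d\,I_d\end{pmatrix},$$
padded with zeros to size $n$. This matrix is positive semidefinite, has rank $d$, and has top eigenvalue $2a\sqrt d$.

Draw $z$ uniformly, and let $x$ be any unit vector computed privately from $A_z$. Write its first $d+1$ coordinates as $(x_0,y)$. Put $w=2x_0y$, so that $\|w\|\le1$. Then
$$x^TA_zx=a\sqrt d\,(x_0^2+\|y\|^2)+a\langle z,w\rangle. \tag{5}$$

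Flipping one sign of $z$ takes $\ell$ unit changes. By group privacy, $x$ is $(1,e/40)$-differentially private as a function of $z$. So any guess $\hat z\in\{-1,1\}^d$ computed from $x$ satisfies
$$\Pr\{\hat z_j=z_j\}\le e\Pr\{\hat z_j\ne z_j\}+e/40 ,$$
and hence errs in each coordinate with probability at least $1/4$.

Take $\hat z=\operatorname{sign}(w)$, breaking ties arbitrarily. Then $\langle z,w\rangle$ is at most the square root of the number of correct guesses. Jensen's inequality gives $\mathbb E\langle z,w\rangle\le\sqrt{3d/4}$. The same argument applies to $-w$. Therefore
$$|\mathbb E\langle z,w\rangle|\le\tfrac78\sqrt d. \tag{6}$$

We will also use the following observation. A random variable in $[0,2a\sqrt d]$ with mean at least $a\sqrt d/8$ is at least $a\sqrt d/16$ with probability at least $1/32$.

For item 1, take $d=k$. From $V$, compute a unit vector $x\perp V$ supported on the first $k+1$ coordinates. One exists because $\dim V\le k$. By (5) and (6), $\mathbb E\,x^TA_zx\ge a\sqrt k/8$, whereas $\lambda_{k+1}(A_z)=0$. The observation proves the claim for random $z$, and hence for some fixed $z$.

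For item 2, let $m$ be the largest index with $t_m\ge\sqrt m/\varepsilon$. Since $\Phi>3/\varepsilon$, such an index exists and $m\ge2$. Put $d=m-1$. Then
$$\Phi\le t_{m+1}+\sqrt m/\varepsilon\le4\sqrt d/\varepsilon .$$
The matrix $A_z$ has rank $d$ and norm at most $\sqrt d/\varepsilon\le t_m$, so it obeys the eigenvalue bounds. By (5) and (6), the loss $\lambda_1(A_z)-x^TA_zx$ has mean at least $a\sqrt d/8$. Since $\|A_zx\|^2\le\lambda_1(A_z)\,x^TA_zx$, the quantity $\lambda_1(A_z)-\|A_zx\|$ is at least half of this loss. The observation finishes the proof. ∎

Item 1 proves Theorem 1.2. Item 2, together with Theorem 5.2, proves Theorem 1.3.

## 7 Conclusions and Open Problems

The coherence lower bound for private singular vectors concerns one formulation of spectral analysis. Removing the top of the spectrum costs $\tilde\Theta(\sqrt k/\varepsilon)$ in the worst case, in every dimension. For positive semidefinite matrices, spectral decay alone is then enough to find the top eigenvectors. Several questions remain.

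1. Our algorithm solves semidefinite programs, whereas private power iteration runs in nearly linear time. Can Theorem 5.1 be achieved at that speed, and with fewer logarithmic factors?
2. Does Theorem 5.1 hold under pure differential privacy?
3. For rows with $q$ nonzero entries, is the error $\sqrt{kq}/\varepsilon$ necessary, or can it be improved to $\sqrt{k+q}/\varepsilon$?

## A Deviation bounds

We use three standard bounds.

- For $g\sim N(0,1)$, we have $\Pr\{|g|>t\}\le e^{-t^2/2}$.
- For $0<\xi\le1$, we have $\Pr\{|\chi^2_T/T-1|>\xi\}\le2e^{-T\xi^2/8}$.
- For a $T\times m$ standard Gaussian matrix with $T\ge m$, each of the events $\sigma_{\max}>\sqrt T+\sqrt m+t$ and $\sigma_{\min}<\sqrt T-\sqrt m-t$ has probability at most $e^{-t^2/2}$ [DS01, Theorem II.13].

**Fact A.1.**

1. *If $\Pi$ is an orthogonal projection of rank $r$, then $\|\Pi G\Pi\|\le2\sqrt r+\sqrt{2L}$ except with probability $e^{-L}$.*
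2. *The mean square of $400L^3$ samples of a centered Gaussian is within a factor $1\pm\frac1{5L}$ of its variance, except with probability $2e^{-2L}$.*
3. *Let $m\le6400kL$, and let $\Gamma\succ0$ be $m\times m$. The second-moment matrix of $T'=600^2kL$ samples from $N(0,\Gamma)$ lies between $\frac23\Gamma$ and $\frac43\Gamma$, except with probability $e^{-L}$.*

*Proof.* For item 1, the restriction of $G$ to the range of $\Pi$ is distributed as $(H+H^T)/2$, where $H$ is an $r\times r$ standard Gaussian matrix. Item 2 is the $\chi^2$ bound with $\xi=1/(5L)$. For item 3, whiten the samples and take $t=2\sqrt L$. Then $\sqrt m+t\le\sqrt{T'}/7$, and we use $(6/7)^2\ge2/3$ and $(8/7)^2\le4/3$. ∎
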